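\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{TEO}{Theorem}[section]
\newtheorem{LEM}[TEO]{Lemma}
\newtheorem{COR}[TEO]{Corollary}
\newtheorem{CLA}[TEO]{Claim}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Co}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Mat}{Mat}

\begin{document}

\title[Orbits on a very general abelian variety]{A short proof of the bound for orbits of zero-cycles on a very general abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\setlength{\parskip}{.1 in}

\begin{abstract}
Let $A$ be a very general abelian variety of dimension $g\geq 3$. Colombo, Martin, Naranjo and Pirola proved that a fiber of $A^k\to CH_0(A)$ of dimension $d>0$ forces $k\geq d+(g+1)/2$, assuming $d\leq g$ when $g$ is odd. We give a short proof in which one specialization and a monodromy argument take the place of induction and Generic Vanishing. It needs no restriction on $d$ and yields the stronger inequality $k\geq d+1+(g-1)(g-2)/4$. In particular, the covering gonality and the degree of irrationality of $A$ grow at least quadratically with $g$.
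\end{abstract}

\maketitle

\section{Introduction and Results}

The \emph{degree of irrationality} $\irr(V)$ of an irreducible complex projective variety $V$ is the least $k$ for which there is a dominant rational map $V\dashrightarrow \PP^{\dim V}$ of degree $k$. For curves this is the gonality. Alzati and Pirola showed in \cite{AP2} that $\irr(A)\geq g+1$ for every abelian variety $A$ of dimension $g$. The exact value for abelian surfaces is determined in the recent preprint \cite{HJY}. In higher dimension much less is known, and the best lower bounds for very general $A$ come from zero-cycles.

An \emph{orbit of degree $k$} is a fiber of the map $A^k\to CH_0(A)$ sending $(x_1,\ldots,x_k)$ to $\{x_1\}+\dots+\{x_k\}$. It is a countable union of closed subvarieties, and its dimension is the largest of their dimensions. We write $\nu_d(A)$ for the least $k$ such that a general point of $A$ is the first coordinate of a point in an orbit of degree $k$ and dimension at least $d$.

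\begin{remark}\label{remark}
Let $V$ be smooth projective of dimension $d$, let $f:V\to A$ be generically finite on its image, and let $h:V\to\PP^d$ be a surjective morphism of degree $k$. The cycles $f_*h^{-1}(t)$, for general $t\in\PP^d$, are rationally equivalent to each other. Their supports sweep out a dense subset of $f(V)$, so they give an orbit of degree $k$ and dimension at least $d$.
\end{remark}

Suppose now that $A$ is very general, with a polarization of any fixed type. Orbits of positive dimension were excluded by Pirola \cite{P} for $k=2$ and $g\geq 3$, and by Alzati and Pirola \cite{AP} for $k=3$ and $g\geq 4$. Voisin \cite{V} excluded them when $g$ is exponentially large in $k$, and Martin \cite{M} when $g\geq 2k-2\geq 4$. Colombo, Martin, Naranjo and Pirola \cite[Th.~1.1]{CMNP} then proved that, for $g\geq 3$, an orbit of degree $k$ and dimension $d>0$ satisfies
\begin{equation}\label{old}
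k\geq d+(g+1)/2,
\end{equation}
provided that $g$ is even or $d\leq g$. Their proof runs the induction of \cite[\S\S3--4]{M}, which splits off one elliptic factor at a time until an abelian surface remains. The hypothesis of that induction is verified with Generic Vanishing theory and, for odd $g$, a further study of Gauss maps.

In this note we prove \eqref{old} directly. The argument gives more at no extra cost.

\begin{TEO}\label{mainthm}
Let $A$ be a very general abelian variety of dimension $g\geq 3$ and let $d\geq 1$. If $A$ has an orbit of degree $k$ and dimension at least $d$, then
$$k\ \geq\ d+1+\frac{(g-1)(g-2)}{4}.$$
In particular \eqref{old} holds, and $\nu_d(A)\geq d+(g+1)/2$.
\end{TEO}

Resolving indeterminacies and applying Remark \ref{remark}, we get:

\begin{COR}\label{cor}
Let $A$ be as above. If a variety $V$ of dimension $d\geq 1$ has a rational map to $A$ which is generically finite on its image, then $\irr(V)\geq d+1+(g-1)(g-2)/4$. Thus every curve in $A$ has gonality at least $2+(g-1)(g-2)/4$, and
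$$\irr(A)\geq (g^2+g+6)/4.$$
\end{COR}

To our knowledge the earlier lower bounds for these invariants were at best linear in $g$. Quadratic behavior for the orbit of $k\{0_A\}$ was suggested by Voisin in the introduction of \cite{V}, on the evidence of Pirola's genus bound \cite{P2}.

Two ideas are taken from the earlier proofs. One is Pirola's method of specializing to a non-simple abelian variety and projecting to a factor \cite{P}. The other is to let this factor be a surface $D$ and to count dimensions with Mumford's symplectic form on $D^k$, as in \cite{AP,M,CMNP}. The difference is that we reach $D$ in one step, choosing the projection at a point where a period map has maximal rank. We then show that all $\binom{g-1}{2}$ moduli of the complementary factor contribute to the dimension of the image in $D^k$ (Claim \ref{claim}).

That statement was suggested by theorems of Ax--Schanuel type \cite{BCFN} and their use for Betti maps \cite{G}. Voisin \cite{V3} has recently applied such a theorem to a different question on the Chow ring of $A$. The use of a normal subgroup of the monodromy group is also familiar in that subject (see \cite{An}). Our proof relies on none of these results. Besides standard facts on abelian varieties and cycles, it uses only the following two theorems.

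\noindent\emph{Mumford's theorem} (\cite{Mu}, \cite[Prop.~10.24]{V2}). Let $\omega$ be a holomorphic $2$-form on a smooth projective surface $D$ and put $\omega_k=\sum_j\mathrm{pr}_j^*\omega$. Let $f,f':V\to D^k$ be morphisms from a smooth variety. If $f(v)$ and $f'(v)$ have the same class in $CH_0(D)$ for every $v\in V$, then $f^*\omega_k=f'^*\omega_k$.

\noindent\emph{Generic local triviality} (\cite[Cor.~5.1]{Ve}). A dominant morphism of complex varieties is a topological fiber bundle over a dense Zariski open subset of the target.

Section 2 constructs the specialization and deduces Theorem \ref{mainthm} from Claim \ref{claim}. Section 3 proves the claim.

\section{Proofs}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Fix $k$, $d$, and an irreducible fine moduli space of polarized abelian $g$-folds with level structure. Suppose that the abelian varieties with an orbit of degree $k$ and dimension at least $d$ do not lie in a countable union of proper closed subsets. The sum map $A^k\to A$ is constant on an orbit, and a translation makes it zero. The irreducible $d$-dimensional subvarieties of orbits with sum zero are parametrized by countably many subvarieties of a relative Hilbert scheme, so one of these dominates the moduli space. After cutting it down and passing to open subsets we obtain:
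\begin{itemize}
\item a family $\cA\to S$, with $S$ irreducible and \'etale over the moduli space;
\item a locally closed subvariety $Z\subset\cA\times_S\dots\times_S\cA$, whose projections $x_1,\ldots,x_k:Z\to\cA$ have sum zero, such that $Z\to S$ is smooth and topologically locally trivial, and each fiber $Z_s$ is irreducible, of dimension $d$, and contained in an orbit.
\end{itemize}

\emph{The specialization.} Over a small ball in $S$ write $\cA_s=\Co^g/(\Delta\ \ \tau(s))\Z^{2g}$. Here $\Delta$ is the diagonal matrix of the polarization type, and $\tau$ is an open embedding of the ball in the Siegel upper half space. On a small ball $U\subset Z$ lying over it, lift $x_1,\ldots,x_k$ holomorphically to $\Co^g$, and take the lifts as the columns of a $g\times k$ matrix $X$. Regarding $\tau$ as a function on $U$, put $\Pi(z)=(\Delta\ \ \tau(z)\ \ X(z))$ and
$$\Phi:\Mat_{2\times g}(\Co)\times U\longrightarrow \Mat_{2\times(2g+k)}(\Co),\qquad \Phi(a,z)=a\,\Pi(z).$$
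The set where $\dd\Phi$ attains its largest rank is non-empty, open, and stable under rescaling $a$. Since the map $(a,z)\mapsto(a,\tau(z))$ is open, this set contains a point $(u,z_0)$ such that $u$ has rank $2$ and both $u$ and $\tau(z_0)$ have entries in $\Q(i)$. Rescale $u$ so that $u\Delta$ and $u\tau(z_0)$ have entries in $\Z[i]$. By our choice,
\begin{equation}\label{rank}
\text{$\Phi$ has constant rank near $(u,z_0)$.}
\end{equation}
If $s_0\in S$ is the image of $z_0$, then $u$ defines a homomorphism
$$p_0:\cA_{s_0}\longrightarrow D:=(\Co/\Z[i])^2.$$

The pairs $(s,p)$, with $p:\cA_s\to D$ a homomorphism, form a scheme locally of finite type, which we give the reduced structure. Near $(s_0,p_0)$ the map induced by $p$ on lattices is constant, so the complex matrix $a$ of $p$ satisfies $a(\Delta\ \ \tau(s))=u(\Delta\ \ \tau(s_0))$. This says that $a=u$ and $u\tau(s)=u\tau(s_0)$. Conversely, $u$ defines a homomorphism for every such $s$. Our scheme is therefore, near $(s_0,p_0)$, the submanifold of $S$ given by $u(\tau-\tau(s_0))=0$. Its dimension is $\binom{g-1}{2}$, because the symmetric matrices killed by $u$ form the space $\mathrm{Sym}^2(\ker u)$.

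Let $S_u$ be a smooth irreducible Zariski neighborhood of $(s_0,p_0)$ in this scheme. Then $Z_u=Z\times_SS_u$ is smooth and irreducible of dimension $d+\binom{g-1}{2}$, and it carries the morphism
$$y=(p\circ x_1,\ldots,p\circ x_k):Z_u\longrightarrow \ker(D^k\xrightarrow{\ +\ } D).$$
Near $z_0$ we identify $Z_u$ with $\{z\in U: u\tau(z)=u\tau(z_0)\}$. There $y$ is given by the $2\times k$ matrix $uX$.

\emph{The dimension count.} Let $\omega$ be the standard $2$-form on $D$. Writing tangent vectors to $D^k$ as matrices with two rows in $\Co^k$, we have
\begin{equation}\label{omega}
\omega_k\left(\binom{w_1}{w_2},\binom{w_1'}{w_2'}\right)=w_1\cdot w_2'-w_2\cdot w_1',
\end{equation}
where the dot is the standard bilinear form. The dot product is non-degenerate on the vectors with sum zero, so $\omega_k$ is symplectic on the $(2k-2)$-dimensional target of $y$.

Mumford's theorem applies to the two maps $Z_u\times_{S_u}Z_u\to D^k$ induced by $y$. Let $z\in Z_u$ lie in the fiber $Z_s$. Evaluating the two pullbacks of $\omega_k$ on the tangent vectors $(v,0)$ and $(t,t)$ at $(z,z)$ gives
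\begin{equation}\label{orth}
\omega_k(\dd y(v),\dd y(t))=0\qquad\text{for all } v\in T_zZ_s,\ t\in T_zZ_u.
\end{equation}
The remaining ingredient is proved in the next section.

\begin{CLA}\label{claim}
The morphism $y$ is generically finite on its image.
\end{CLA}

Granting this, $\dd y$ is injective at a general $z$. By \eqref{orth} it embeds $T_zZ_s$ and $T_zZ_u$ as mutually orthogonal subspaces of a symplectic space of dimension $2k-2$. Hence
$$d+\left(d+\binom{g-1}{2}\right)\leq 2k-2,$$
which is the stated inequality. It implies \eqref{old} for $g\geq 4$ because then $\binom{g-1}{2}\geq g-1$, and for $g=3$ because $k-d$ is an integer. The bound on $\nu_d(A)$ follows from its definition.
\end{proof}

\section{Monodromy and Proof of Claim \ref{claim}}

We need two lemmas. The first describes the loops and the tangent vectors of $Z_s$.

For a smooth irreducible locally closed subvariety $V$ of an abelian variety, let $\langle V\rangle$ be the abelian subvariety generated by $V-V$. It is the image of the Albanese variety of a smooth compactification of $V$. Consequently the loops of $V$ span $H_1(\langle V\rangle,\Q)$. Moreover, an invariant $1$-form which vanishes on a ball in $V$ vanishes on $\langle V\rangle$, so the tangent vectors of any such ball span $\Lie\langle V\rangle$.

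\begin{LEM}\label{R}
There is a non-zero subspace $R\subset\Q^k$ such that, for all $s\in S$,
$$H_1(\langle Z_s\rangle,\Q)=H_1(\cA_s,\Q)\otimes R\qquad\text{and}\qquad \Lie\langle Z_s\rangle=\Lie(\cA_s)\otimes R.$$
\end{LEM}

\begin{proof}
For very general $s$ we have $\mathrm{End}(\cA_s)=\Z$, so every abelian subvariety of $\cA_s^k$ is the image of an integer matrix. This gives the first equality at one point $s$, with $R\neq 0$ since $d>0$. Both sides are sub-local systems of $H_1(\cA_s^k,\Q)$, as $Z\to S$ is locally trivial, so they agree everywhere. Tensoring with $\mathbb R$ gives the second equality.
\end{proof}

The second lemma turns \eqref{orth} into linear relations, with constant coefficients, between the columns of $\Pi$ along a fiber of $y$. It is here that the choice of $u$ matters.

\begin{LEM}\label{relation}
Let $z\in Z_u$ be close to $z_0$, let $v\in T_zZ_s$, and let $\ell\in\Co^k$ be the first row of $\dd y(v)=u\,\dd X(v)$. There is a vector $m\in\Co^{2g+k}$, whose last $k$ entries are $\ell$, such that $\Pi(z')m=0$ for all $z'\in Z_u$ near $z$ with $y(z')=y(z)$.
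\end{LEM}

\begin{proof}
Let $I$ be the image of $\dd\Phi$ at $(u,z)$. Since
$$\dd\Phi_{(u,z)}(a,t)=\big(a\Delta\quad a\tau+u\,\dd\tau(t)\quad aX+u\,\dd X(t)\big),$$
a matrix $(0\ \ 0\ \ w)$ lies in $I$ exactly when $w\in\dd y(T_zZ_u)$. By \eqref{orth}, the linear form $(0\ \ 0\ \ w)\mapsto\omega_k(\dd y(v),w)$ therefore extends to a linear form $\lambda$ on $\Mat_{2\times(2g+k)}(\Co)$ which vanishes on $I$. Define the column vector $m$ by $\lambda\binom{0}{b}=bm$ for all rows $b$. By \eqref{omega} its last $k$ entries are $\ell$.

By \eqref{rank} and the constant rank theorem, the image of $\dd\Phi$ is locally constant along the fibers of $\Phi$. For $z'$ as in the statement we have $\Phi(u,z')=\Phi(u,z)$, so $I$ contains $\dd\Phi_{(u,z')}(a,0)=a\,\Pi(z')$ for every $a$. Taking $a=\binom{0}{\beta}$ and applying $\lambda$ gives $\beta\,\Pi(z')m=0$ for every row $\beta\in\Co^g$.
\end{proof}

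We now continue these relations analytically. For $z\in Z_s$ put
$$M_z=\Big\{(\xi,\ell)\in\Lie(\cA_s)\times\Z^k:\ \exp\xi=\sum_j\ell_jx_j(z)\Big\}\otimes_\Z\Q.$$
These spaces form a local system on $Z$, and there is an exact sequence
$$0\longrightarrow H_1(\cA_s,\Q)\longrightarrow M_z\longrightarrow\Q^k\longrightarrow 0$$
with trivial monodromy on the quotient. The projection $(\xi,\ell)\mapsto\xi$ extends to a linear map $M_z\otimes\Co\to\Lie(\cA_s)$, which depends holomorphically on $z$ and is injective on the rational space $H_1(\cA_s,\Q)$. Over $U$, the lattice basis and the lifts of the $x_j$ give a basis of $M_z$ in which this map has matrix $\Pi(z)$. We call it $\Pi(z)$ everywhere.

\begin{proof}[Proof of Claim \ref{claim}]
Choose a smooth dense Zariski open subset $Y$ of $\overline{y(Z_u)}$ over which $y$ is smooth and topologically locally trivial, and put $Z^\circ=y^{-1}(Y)$. Fix $z\in Z^\circ$ close to $z_0$. Let $F=Z_s\cap Z^\circ$ be the fiber of $Z^\circ\to S_u$ through $z$, and let $L$ be the connected component through $z$ of the fiber of $y$. We must show that $L$ is a point.

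Write $M=M_z$ and $H=H_1(\cA_s,\Q)$. The group $\pi_1(Z^\circ,z)$ acts on $M$ by monodromy. A loop $\gamma$ in $F$, with class $[\gamma]=(h_1,\ldots,h_k)\in H^k=H\otimes\Q^k$, fixes $H$ pointwise and adds $h_j$ to the lift of $x_j$. Thus
\begin{equation}\label{vertical}
\gamma m-m=[\gamma]\cdot\ell:=\sum_j\ell_jh_j\qquad\text{if $m\in M_\Co$ has image $\ell\in\Co^k$.}
\end{equation}
Since $\langle F\rangle=\langle Z_s\rangle$, the classes $[\gamma]$ span $H\otimes R$ by Lemma \ref{R}. The image $G$ of $\pi_1(L,z)$ in $\pi_1(Z^\circ,z)$ is the kernel of the map to $\pi_1(Y,y(z))$, so it is a normal subgroup. Consider the subspace
$$Q=\{m\in M_\Co:\ \Pi(z)(\delta m-m)=0\text{ for all }\delta\in G\}.$$

\emph{Step 1: the image of $Q$ in $\Co^k$ contains $R$.} Let $m$ be given by Lemma \ref{relation}. The relation $\Pi m=0$ holds on $L$ near $z$. Continuing it along a loop $\delta$ in $L$ gives $\Pi(z)\delta m=0$, and so $m\in Q$.

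The space $Q$ does not change when $z$ moves in a small ball of $F$. Indeed, $G$ remains the kernel of the map to $\pi_1(Y)$, the vector $\delta m-m$ lies in $H_\Co$, and the restriction of $\Pi(z)$ to $H_\Co$ depends only on $s$. Hence the image of $Q$ contains the first row of $u\,\dd X(v)$ for every tangent vector $v$ of this ball. By Lemma \ref{R} the matrices $\dd X(v)$ span $\Co^g\otimes R$. As the first row of $u$ is non-zero, the rows obtained span $R_\Co$.

\emph{Step 2: $Q$ contains $H$.} Let $m\in Q$, let $\delta\in G$, and let $\gamma$ be a loop in $F$. Then $\delta'=\gamma^{-1}\delta\gamma$ lies in $G$, and since $\gamma$ acts trivially on $H_\Co$,
$$\delta\gamma m-\gamma m=\gamma(\delta'm-m)=\delta'm-m.$$
It follows that $\gamma m\in Q$. By Step 1 we may choose $m$ with image a non-zero $\ell\in R$. Then \eqref{vertical} shows that $Q$ contains $c\cdot\ell$ for every $c\in H\otimes R$. Taking $c=h\otimes\ell$ gives $(\ell\cdot\ell)h\in Q$ for every $h\in H$, and $\ell\cdot\ell>0$ because $\ell$ is rational.

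\emph{Step 3: $L$ is a point.} By Steps 1 and 2, $Q$ contains the inverse image $M_R\subset M$ of $R$. For $m\in M_R$ and $\delta\in G$, the vector $\delta m-m$ lies in $H$ and is killed by $\Pi(z)$, so it is zero. Thus $G$ acts trivially on $M_R$.

In particular $G$ acts trivially on $H$, so $\tau$ continues to a single-valued holomorphic map from $L$ to the Siegel upper half space, which is isomorphic to a bounded domain. A bounded holomorphic function on $L$ extends to a smooth compactification and is therefore constant. So $\tau$ is constant on $L$. Since $\tau$ is a local coordinate on $S$ and $L$ is irreducible, we get $L\subset F\subset\cA_s^k$.

Formula \eqref{vertical} now applies to every loop $\delta$ in $L$. It shows that $[\delta]\in H\otimes R$ satisfies $[\delta]\cdot\ell=0$ for all $\ell\in R$. The dot product is positive definite on $R$, so $[\delta]=0$. Hence $\langle L\rangle=0$, and $L$ is a point.
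\end{proof}

\end{document}
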